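\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\newtheorem{thrm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{corr}{Corollary}
\newtheorem{defi}{Definition}
\def\obs{{\flushleft\bf Remark. }}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\D{\mathbb{D}}
\def\Hor{\mathcal{H}}

\begin{document}

\title{Tight contact structures in dimension at least 5}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53D35, 53D10, 57R17}

\begin{abstract}
We prove that every almost contact structure on a compact manifold of
dimension at least 5 is homotopic to a universally tight contact
structure. In contrast with dimension 3, tightness therefore adds no
restriction on the topology. The main step is the construction, over any
compact contact manifold, of a Liouville cobordism which retracts onto it
and whose convex end has no contractible Reeb orbit.
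\end{abstract}
\maketitle

\section{Introduction}

A contact structure is called {\it tight} if it contains no {\it
overtwisted disc}, and {\it universally tight} if its lift to the
universal covering is tight. Overtwisted structures are topological
objects: on a compact manifold, each homotopy class of almost contact
structures contains exactly one of them up to isotopy, by Eliashberg
\cite{e1} in dimension 3 and by Borman, Eliashberg and Murphy \cite{bem}
in general. The contact structures which come from complex geometry are,
on the contrary, tight.

An instance of this is Belgun's classification of normal $CR$ structures
in dimension 3 \cite{bel}. It ends with the theorem that the underlying
contact structure is tight and is determined by the manifold, and it
contrasts the abundance of overtwisted structures with the scarcity of
tight ones. Indeed, Etnyre and Honda \cite{eh} had just found a 3-manifold
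which carries no tight structure at all. We consider here the question
behind these results: {\it which manifolds, and which homotopy classes of
almost contact structures, admit a tight contact structure?}
\smallskip

In dimension at least 5 there have been two main sources of examples. The
first is symplectic fillings, whose boundaries are tight under mild
hypotheses \cite{nie}, \cite{bem}, \cite{mnw}. Bowden, Crowley and
Stipsicz \cite{bcs} showed that a homotopy class contains a Stein fillable
structure exactly when a certain bordism class vanishes. This covers the
simply connected 5-manifolds, treated earlier by Geiges \cite{ge1}, but it
excludes all aspherical manifolds, and even some homotopy spheres. The
second source is special constructions, such as the examples of Massot,
Niederkr\"uger and Wendl \cite{mnw}, or the Bourgeois structures on
products with a 2-torus, which are tight by \cite{bgm}, \cite{az}. To our
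knowledge, the general question was open in every dimension $2n+1\ge 5$,
and it was open for homotopy spheres.

We answer it in all these dimensions: {\it every almost contact structure
on a compact manifold of dimension at least 5 is homotopic to a
universally tight contact structure} (section 3, Theorem \ref{main}).
Nothing is assumed about the fundamental group or the Chern classes.
\smallskip

The proof replaces the filling, which may not exist, by a cobordism whose
concave end is {\it hypertight}, i.e.\ has no contractible Reeb orbit. We
start with an arbitrary contact structure on $M$, possibly overtwisted, and
construct a Liouville cobordism from $M$ to a hypertight manifold $N$. This
cobordism retracts onto $M$, compatibly with the tangent bundles (Theorem
\ref{cob}). We then forget its symplectic form and turn it upside down.
Thanks to the retraction, surgery transforms it into a Weinstein cobordism
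from $N$ to $M$. Holomorphic discs show that the new contact structure on
$M$ is universally tight.

The new ingredient is Theorem \ref{cob}. It is proved by induction on the
dimension, using Giroux's open books \cite{gi1}. The manifold $N$ is a {\it
spinal open book} in the sense of \cite{lvw}, and the inductive step is
related to Avdek's Liouville connected sum \cite{av}. In spirit the
statement resembles the symplectic domination theorem of Fine and Panov
\cite{fp}, whose proof is different. The other two steps follow known
lines. The surgery argument is that of \cite{bcs}, and the argument with
discs is that of Hofer \cite{ho}, Niederkr\"uger \cite{nie}, and Albers and
Hofer \cite{ah}. The idea of obtaining tight structures by surgery on a
manifold which need not be fillable is used by Bowden, Gironella, Moreno
and Zhou \cite{bgmz}.
\smallskip

Section 2 fixes the terminology and states the results that we quote. In
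section 3 we state Theorem \ref{main} and prove Theorem \ref{cob}. The
cobordism is reversed in section 4, and tightness is proved in section 5.
Section 6 contains some consequences.

\section{Preliminaries: Liouville cobordisms and open books}

{\noindent\bf Convention. } Contact structures are cooriented. Compact
(almost) contact manifolds have no boundary, and may be disconnected. A
symplectic vector bundle is regarded as a complex one, through a compatible
complex structure.
\smallskip

An {\it almost contact structure} on $M^{2n+1}$ is a complex structure on
$\R\oplus TM$. Up to homotopy, this is the same as a cooriented hyperplane
field with a complex structure, so a contact structure determines a
homotopy class of them. Two almost contact structures are {\it stably
homotopic} if they become homotopic after the addition of a trivial complex
bundle. We will use that the homotopy fiber of the stabilization map
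\begin{equation}\label{stab}
SO(2n+2)/U(n+1)\longrightarrow SO/U
\end{equation}
is $2n$-connected. This follows from the fibrations of $SO(2m+2)/U(m+1)$
over $S^{2m}$, with fiber $SO(2m)/U(m)$.

A {\it Liouville cobordism} from $M$ to $N$ is a compact manifold $C$ with
$\partial C=M\sqcup N$, endowed with a 1-form $\Lambda$ such that $d\Lambda$
is symplectic and the {\it Liouville field} $Z$, defined by
$\iota_Zd\Lambda=\Lambda$, points inwards along $M$ and outwards along $N$.
Then $\Lambda$ restricts to contact forms on the {\it concave end} $M$ and
on the {\it convex end} $N$. The flow of $Z$ identifies a collar of each end
with a piece of its symplectization, where $\Lambda=e^t\alpha$. If $M$ is
empty, $C$ is a {\it Liouville domain}. The cobordism is {\it Weinstein} if
$Z$ is gradient-like for a Morse function which is constant on each end. In
dimension $2n+2$, the critical points of such a function have index at most
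$n+1$ \cite{ce}.

\obs The contact form on the concave end can be prescribed, among the
positive forms defining the same contact structure. It suffices to multiply
$\Lambda$ by a large constant and to attach a piece of the symplectization of
$M$. The Reeb orbits on $N$ are only reparameterized.

\begin{defi} A contact form on a compact manifold is {\em hypertight} if
none of its closed Reeb orbits, simple or multiple, is contractible. A
contact structure is hypertight if it is defined by such a form.
\end{defi}

Let $(Q,\lambda)$ be a Liouville domain, $\Gamma:=\partial Q$ and
$\alpha:=\lambda|_\Gamma$. Let $\psi$ be a symplectomorphism of $Q$ equal to
the identity near $\Gamma$, and let $\theta:Y\rightarrow S^1$ be its mapping
torus. Interpolating between $\lambda$ and $\psi^*\lambda$, we get a 1-form
$\beta$ on $Y$ which is equal to $\lambda$ near $\partial Y=\Gamma\times S^1$
and whose differential restricts to $d\lambda$ on each fiber. The {\it
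contact open book} defined by $(Q,\lambda,\psi)$ is the manifold
$Y\cup(\Gamma\times D^2)$, with the contact form
\begin{equation}\label{ob}
\beta+K\,d\theta\ \mbox{ on }Y,\qquad
h_1\alpha+h_2\,d\theta\ \mbox{ on }\Gamma\times D^2 .
\end{equation}
Here $K$ is a large constant, and $h_1,h_2$ are functions of the radius
$\varrho$ of $D^2$, chosen so that the two expressions match smoothly. They
satisfy $h_1>0$, and $h_1h_2'-h_1'h_2>0$ for $\varrho>0$; near the center,
$h_1$ and $h_2/\varrho^2$ are positive constants. By Gray's theorem, the
contact manifold does not depend on $\beta$, $K$, $h_1$, $h_2$.
\smallskip

We will use the following four theorems.

\begin{enumerate}
\item[(A)] (Borman--Eliashberg--Murphy \cite{bem}.) Every almost contact
structure on a compact manifold is homotopic to a contact structure.
\item[(B)] (Giroux, Giroux--Mohsen \cite{gi1}; see also \cite{gi2},
\cite[\S 7.3]{ge3}, \cite{bhh}.) Every compact connected contact manifold of
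dimension at least 3 is contactomorphic to a contact open book.
\item[(C)] (Eliashberg \cite{e2}, \cite[Theorem 13.1]{ce}.) Let $W$ be a
compact cobordism from $N$ to $M$, of dimension $2n+2\ge6$, obtained from a
collar of $N$ by attaching handles of index at most $n+1$. Let $\alpha$ be a
contact form on $N$, and let $J$ be an almost complex structure on $W$ which
is compatible with $d(e^t\alpha)$ near $N$. Then $W$ has a Weinstein
structure whose Liouville form is $e^t\alpha$ near $N$ and whose compatible
almost complex structures are homotopic to $J$.
\item[(D)] (Geiges \cite{ge2}, Ding--Geiges \cite{dg}; see also \cite{bcs}.)
Consider two stably homotopic almost contact structures on a compact
connected manifold of dimension $2n+1\ge5$. Then the second is homotopic to
the connected sum of the first with a Stein fillable contact structure on
$S^{2n+1}$.
\end{enumerate}

In (D), the connectivity of (\ref{stab}) shows that the two structures differ
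by a stably trivial structure on the sphere, and the quoted papers realize
all of these on boundaries of Stein domains.

\section{Main statement. Cobordisms to hypertight manifolds}

The next two sections will complete the proof of the following result:

\begin{thrm}\label{main}
Every almost contact structure on a compact manifold of dimension
$2n+1\ge5$ is homotopic to a universally tight contact structure.

This contact structure can be chosen to be the convex end of a Weinstein
cobordism whose concave end is hypertight.
\end{thrm}

In this section we construct the hypertight manifold. It first appears at
the other end of a cobordism.

\begin{defi}\label{adm}
A Liouville cobordism $(C,\Lambda)$ from $M$ to $N$ is {\em admissible} if:
\begin{enumerate}
\item[(a)] there is a continuous map $\Theta$ from $C$ to a torus, equal to
$1$ on $M$, which sends every closed Reeb orbit of $\Lambda|_N$ to a
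non-contractible loop;
\item[(b)] there are a retraction $r:C\rightarrow M$ and an isomorphism of
complex vector bundles $TC\simeq r^*(TC|_M)$ which is the identity over $M$.
\end{enumerate}
\end{defi}

In particular $\Lambda|_N$ is hypertight. The model to keep in mind is the
complement of a Darboux ball in the unit cotangent disc bundle of a flat
torus $T^{n+1}$. The closed Reeb orbits are the closed geodesics. If we view
$T^*T^{n+1}$ as $(\C^*)^{n+1}\subset\C^{n+1}$, the retraction is the radial
projection from the center of the ball.

\begin{thrm}\label{cob}
Every compact contact manifold, of any odd dimension, is the concave end of
an admissible Liouville cobordism.
\end{thrm}

The proof is by induction on the dimension, and it occupies the rest of this
section. The components of $M$ can be treated separately, so we suppose $M$
connected. We fix a smooth function $\chi:\R\rightarrow[0,\infty)$ with
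$$\chi=0\mbox{ on }(-\infty,0],\qquad \chi'>0\mbox{ on }(0,\infty),\qquad
\chi(1)=1,$$
and we set $\chi(-\infty):=0$.
\medskip

{\noindent\bf The base. } Let $D:=\{z\in\C:\ |z|\le e\}$, with the Liouville
form $|z|^2d\theta$, where $\theta=\arg z$. Embed $D$ symplectically in the
cylinder $(\R\times S^1,dp\wedge dq)$. As $D$ is simply connected, there is a
compactly supported function $h$ such that
$$\sigma:=p\,dq+dh$$
is equal to $|z|^2d\theta$ on $D$. Choose $p_0$ such that $D$ and the support
of $h$ lie in $\{|p|<p_0\}$. We identify the cylinder with a punctured plane
$$S:=\C\smallsetminus\{c\},\qquad c\notin D,$$
by an orientation-preserving diffeomorphism equal to the identity on $D$.
Consider the smooth functions
$$v_-:=\chi(\log|z|^2),\qquad v_+:=\chi(\log(|p|/p_0)).$$
The set $\{v_+\le1\}$ is compact, $\{v_-\le1\}$ is contained in $D$, and $v_+$
vanishes on $D$. If $Z_S$ is the Liouville field of $\sigma$, then
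\begin{equation}\label{zs}
Z_S.v_\pm>0\ \mbox{ where }0<v_\pm\le1,\qquad
dv_\pm=0\ \mbox{ where }v_\pm=0 .
\end{equation}
Let $\Theta_S:S\rightarrow S^1$ be homotopic to $q$ and equal to $1$ on $D$.
Each positive level set of $v_+$ consists of two circles, on which $\Theta_S$
has degree $\pm1$.

The pair of pants $\{v_-\ge1,\ v_+\le1\}$ is then a Liouville cobordism from
one circle to two circles. It satisfies (a) with $\Theta_S$. It satisfies (b)
with the radial retraction, its tangent bundle being trivialized by the
inclusion in $\C$. This proves Theorem \ref{cob} in dimension 1.
\medskip

{\noindent\bf The fiber. } Suppose now that $\dim M\ge3$. By (B), $M$ is the
contact open book of some $(Q,\lambda,\psi)$; we keep the notation of section
2. By induction there is an admissible cobordism $C_\Gamma$ from
$\Gamma=\partial Q$ to some $\Gamma^+$, and we may suppose that its Liouville
form restricts to $e^2\alpha$ on $\Gamma$. Define
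$$Q':=Q\cup([0,2]\times\Gamma),\qquad
F:=Q'\cup C_\Gamma\cup([0,\infty)\times\Gamma^+).$$
The two cylinders are pieces of symplectizations, and $t$ denotes the first
coordinate on either of them. The Liouville forms fit together into a form on
$F$, still denoted by $\lambda$. Its Liouville field $Z_F$ is $\partial_t$ on
the cylinders. The admissibility of $C_\Gamma$ provides:
\begin{itemize}
\item a map $\Theta_F$ from $F$ to a torus, equal to $1$ on $Q'$, which sends
the closed Reeb orbits of $\{1\}\times\Gamma^+$ to non-contractible loops;
\item a retraction $\rho:F\rightarrow Q'$, which sends $F\smallsetminus Q'$
into $\partial Q'$, and a complex isomorphism $TF\simeq\rho^*TQ'$ equal to the
identity over $Q'$.
\end{itemize}
Let $u_-$ be equal to $0$ on $Q$, to $\chi(t)$ on $[0,2]\times\Gamma$, and to
$\chi(2)$ outside $Q'$. It is continuous on $F$, and smooth near
$\{u_-\le1\}$. Let $u_+$ be equal to $\chi(t)$ on $[0,\infty)\times\Gamma^+$
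and to $0$ elsewhere. As on $S$, we have
\begin{equation}\label{zf}
Z_F.u_\pm>0\ \mbox{ where }0<u_\pm\le1,\qquad
du_\pm=0\ \mbox{ where }u_\pm=0 .
\end{equation}
\smallskip

{\noindent\bf The total space. } Extend $\psi$ to $F$ by the identity, and
extend $\beta$ by $\lambda$ to the mapping torus of $F$. Let $E^*$ be the
pull-back of this mapping torus by
$\theta:S\smallsetminus\{0\}\rightarrow S^1$. It is an $F$-bundle over
$S\smallsetminus\{0\}$, containing the product
$(F\smallsetminus Q)\times(S\smallsetminus\{0\})$. We extend this product over
the origin, and obtain a manifold
$$E:=E^*\cup\big((F\smallsetminus Q)\times S\big)$$
with a submersion $\pi:E\rightarrow S$. It is the disjoint union of the open
{\it product part} $(F\smallsetminus Q)\times S$ and of a closed subset $E_Q$,
which is a $Q$-bundle over $S\smallsetminus\{0\}$.

The form $\beta$ is defined on $E$, and is equal to $\lambda$ on the product
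part. The maps $u_\pm$ and $\Theta_F$ are also defined on $E$, since they are
constant on $Q$. For a constant $K>0$, we set
$$\Lambda:=\beta+K\pi^*\sigma,\qquad H_\pm:=u_\pm+v_\pm\circ\pi,$$
$$C:=\{H_-\ge1\}\cap\{H_+\le1\},\qquad N:=\{H_+=1\}.$$
The next three Lemmas show that $(C,\Lambda)$ is the required cobordism.

\begin{lem}\label{liou}
For large $K$, $(C,\Lambda)$ is a Liouville cobordism from $\{H_-=1\}$ to $N$,
and its concave end is contactomorphic to $M$.
\end{lem}
\begin{proof}
The set $C$ is closed. At each of its points $u_+\le1$ and $v_+\le1$, and one
of $u_-$, $v_-$ is at least $1/2$. In either case these inequalities define a
compact subset of $E$, so $C$ is compact. As $H_+$ vanishes on $\{H_-\le1\}$,
the level sets $\{H_\pm=1\}$ are disjoint and contained in $C$.

The form $d\beta$ is non-degenerate on the vertical bundle $V:=\ker d\pi$. Let
$\Hor$ be the orthogonal of $V$ for $d\beta$. It is also the orthogonal of $V$
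for $d\Lambda$, and $d\pi$ identifies it with $\pi^*TS$. We can write
\begin{equation}\label{hor}
d\Lambda|_\Hor=(g+K)\,\pi^*d\sigma,
\end{equation}
where the function $g$ does not depend on $K$ and vanishes on the product
part. Hence $d\Lambda$ is symplectic on $C$ as soon as $K>\max_C|g|$.

We check that the Liouville field $Z$ satisfies $Z.H_\pm>0$ on $\{H_\pm=1\}$.
On the product part $Z=Z_F+Z_S$, so
$$Z.H_\pm=Z_F.u_\pm+Z_S.v_\pm,$$
which is positive by (\ref{zs}) and (\ref{zf}). On $E_Q\cap\{H_\pm=1\}$ we have
$du_\pm=0$ and $v_\pm=1$. By (\ref{hor}), the projection of $Z$ is determined
by
$$(g+K)\,\iota_{d\pi(Z)}d\sigma=K\sigma+\beta|_\Hor .$$
So $d\pi(Z)$ converges to $Z_S$, uniformly on $C$, when $K\rightarrow\infty$.
For large $K$, (\ref{zs}) then gives $Z.H_\pm=dv_\pm(d\pi(Z))>0$ on
$E_Q\cap\{H_\pm=1\}$. Thus $(C,\Lambda)$ is a Liouville cobordism.

The intersection of $\{H_-=1\}$ with $E_Q$ is the mapping torus $Y$, lying over
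the circle $|z|^2=e$, and $\Lambda$ restricts to $\beta+Ke\,d\theta$ on it. The
rest of $\{H_-=1\}$ is the product of $\Gamma$ with the open disc of revolution
$$\{(t,z)\in(0,1]\times\C:\ \chi(t)+\chi(\log|z|^2)=1\},$$
and there $\Lambda=e^t\alpha+K|z|^2d\theta$. This disc is flat, with $t=1$, near
its center. When we leave the center along a meridian, $h_1:=e^t$ is
non-increasing, $h_2:=K|z|^2$ is non-decreasing, and their derivatives do not
vanish together. Hence $h_1h_2'-h_1'h_2>0$, and we recognize the contact open
book (\ref{ob}).
\end{proof}

We fix such a $K$, and identify $M$ with $\{H_-=1\}$.

\begin{lem}\label{orb}
The map $\Theta:=(\Theta_F,\Theta_S\circ\pi)$ satisfies condition {\em (a)}.
\end{lem}
\begin{proof}
On $M$ we have $u_-\le1$ and $v_-\le1$, hence $\Theta=1$.

Up to parameterization, the Reeb orbits of $N$ are the orbits of the
Hamiltonian field of $H_+$. This field is the sum of the Hamiltonian fields of
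$u_+$ and of $v_+\circ\pi$. The first is vertical: it vanishes on $E_Q$, and on
the product part it is the Hamiltonian field of $u_+$ on $F$. The second lies
in $\Hor$, because $v_+\circ\pi$ is constant on the fibers. By (\ref{hor}), the
projection $z$ of an orbit $\gamma$ therefore satisfies
$$\dot z=\frac{1}{g(\gamma)+K}\,X(z),$$
where $X$ is the Hamiltonian field of $v_+$ on $(S,d\sigma)$. In particular
$v_+$ is constant along $z$.

Let $\gamma$ be closed. If this constant is positive, then $z$ runs along a
level circle of $v_+$, with a speed which never vanishes. So $\Theta_S\circ z$
has non-zero degree. If the constant is zero, then $z$ is stationary and
$u_+=1$ along $\gamma$. Thus $\gamma$ is a closed Reeb orbit of
$\{1\}\times\Gamma^+$, contained in one fiber, and $\Theta_F\circ\gamma$ is not
contractible.
\end{proof}

\begin{lem}\label{retr}
The cobordism $(C,\Lambda)$ satisfies condition {\em (b)}.
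\end{lem}
\begin{proof}
Let $E'$ be constructed in the same way as $E$, but with $Q'$ instead of $F$
and with the whole plane $\C$ instead of $S$. The function $H_-$ is defined on
$E'$ by the same formula, and its level set $\{H_-=1\}$ is again $M$. The
vertical bundle $V'$ of $E'$ is symplectic.

The retraction $\rho$ is the identity on $Q'$ and preserves
$F\smallsetminus Q$, so it commutes with $\psi$. Applying it in each fiber, and
using the inclusion $S\subset\C$, we get a map $\bar\rho:E\rightarrow E'$. This
map preserves $H_-$ and is covered by a complex isomorphism
$V\simeq\bar\rho^*V'$. Both are the identity over $M$. By (\ref{hor}), $\Hor$ is
isomorphic over $C$ to the oriented plane bundle $\pi^*TS$, which is
trivialized by the inclusion $S\subset\C$. Therefore
\begin{equation}\label{tc}
TC=V\oplus\Hor\simeq\bar\rho^*(V'\oplus\C).
\end{equation}

The image $\bar\rho(C)$ is contained in $E'_1:=\{H_-\ge1\}\subset E'$. For
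$\tau\in(0,1]$, let $m_\tau:E'\rightarrow E'$ multiply $z$ by $\tau$ and, on the
product part, also multiply the coordinate $t\in(0,2]$ by $\tau$. This is well
defined and continuous, as $\arg z$ does not change. For every point $x$, the
function $\tau\mapsto H_-(m_\tau x)$ tends to $0$ with $\tau$, and its
derivative is positive wherever the function is. For $x\in E_1'$ it thus takes
the value $1$ at a unique $\tau(x)$, which depends continuously on $x$. Letting
$\tau$ decrease from $1$ to $\tau(x)$, we obtain a strong deformation
retraction of $E_1'$ onto $M$.

Let $r':E_1'\rightarrow M$ be the resulting retraction. Over $E_1'$, the bundle
$V'\oplus\C$ is isomorphic, relative to $M$, to the pull-back by $r'$ of its
restriction to $M$. By (\ref{tc}), $r:=r'\circ\bar\rho$ satisfies (b).
\end{proof}

This completes the induction, and the proof of Theorem \ref{cob}.

\obs The two conditions use the two descriptions of $S$. As a cylinder, it has
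essential ends, which gives (a). As a subset of the plane, it allows us to
forget the puncture, which gives (b).

\section{Proof of Theorem 1: reversing the cobordism}

The hypothesis on the dimension enters in this section. The following
Proposition is a case of the surgery method of \cite{bcs}; we give the argument
in the form that we need.

\begin{prop}\label{rev}
Let $(M,\xi)$ be a compact connected contact manifold of dimension $2n+1\ge5$,
and let $(C,\Lambda)$ be a Liouville cobordism from $M$ to $N$ satisfying
condition {\em (b)}. Then there is a Weinstein cobordism from $N$ to $M$ whose
Liouville form restricts to $\Lambda|_N$ on $N$, and which induces on $M$ a
contact structure homotopic to $\xi$ among almost contact structures.
\end{prop}
\begin{proof}
Let $W_0$ be $C$ with the opposite orientation, seen as a cobordism from $N$ to
$M$. Identify $TW_0\oplus\R^2$ with $TC\oplus\C$, by the identity on the first
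factor and a reflection on the second. Along the boundary, the direction of the
new cobordism is $-Z$. The change of sign of $Z$ and the reflection of $\R^2$
compose to a rotation, which is homotopic to the identity. So the stable
complex structures induced by $W_0$ on $N$ and on $M$ are those of the given
contact structures.

Let $\zeta$ be the complex bundle $TC|_M\oplus\C$. By (b), we have a retraction
$r:W_0\rightarrow M$ and a stable isomorphism of real bundles between $TW_0$ and
$r^*\zeta$, which induces this stable complex structure. In other words, $r$ is
a normal map. By surgery below the middle dimension in the interior of $W_0$
\cite[Theorem 1.2]{w1}, we replace it by an $(n+1)$-connected normal map
$r:W\rightarrow M$, and nothing changes near the boundary. In particular $W$ has
a stable complex structure, with the same restrictions to $N$ and $M$ as before.

The map $r$ induces isomorphisms on $\pi_i$ for $i\le n$, and it is still the
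identity on $M$. The inclusion of $M$ in $W$ induces the inverse isomorphisms,
so the pair $(W,M)$ is $n$-connected. Since $n\ge2$, we have $n\le\dim W-4$. In
this range, Wall's theorem on geometrical connectivity \cite[Theorem 3]{w2}
gives a handle decomposition of $W$ relative to $M$ with no handle of index
$\le n$. In the dual decomposition, $W$ is obtained from a collar of $N$ by
attaching handles of index at most $n+1$.

On this collar we put an almost complex structure compatible with the
symplectization of $\Lambda|_N$. The pair $(W,N)$ has cells of dimension at most
$n+1$, and the fiber of (\ref{stab}) is $2n$-connected. So this structure
extends to an almost complex structure on $W$ in the given stable class.
Theorem (C) now makes $W$ a Weinstein cobordism from $N$ to $M$. The contact
structure $\xi_1$ which it induces on $M$ is stably homotopic to $\xi$.

By (D), there is a Stein domain with boundary $(S^{2n+1},\xi_2)$ such that
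$\xi_1\#\xi_2$ is homotopic to $\xi$. We join this domain to the convex end of
$W$ by a Weinstein 1-handle. The concave end is unchanged, and the convex end
becomes $(M,\xi_1\#\xi_2)$.
\end{proof}

\section{Proof of Theorem 1: holomorphic discs}

\begin{prop}\label{tight}
Let $(W,\lambda)$ be a Weinstein cobordism from $N$ to $M$, of dimension
$2n+2\ge6$, such that $\alpha:=\lambda|_N$ is hypertight. Then the contact
structure of $M$ is universally tight.
\end{prop}

We may suppose $W$ connected. It is obtained from a collar of $M$ by attaching
handles of index at least $n+1\ge3$, so $M$ is connected and
$\pi_1(M)\rightarrow\pi_1(W)$ is an isomorphism. Attach to $W$ the negative end
$((-\infty,0]\times N,e^a\alpha)$, and let $X$ be the universal covering of the
resulting manifold. It is an exact symplectic manifold, whose boundary is convex
and is the universal covering $\tilde M$ of $M$. We keep the notation $\lambda$,
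$\alpha$, $a$ for the lifted objects.

An almost complex structure on a symplectization is {\it cylindrical} if it is
invariant under translations, sends $\partial_a$ to the Reeb field, and
restricts to a $d\alpha$-compatible complex structure on $\ker\alpha$. Let $J_0$
be the lift to $X$ of a $d\lambda$-compatible almost complex structure which is
cylindrical on the negative end and near $M$.

Suppose that $\tilde M$ is overtwisted. By \cite{bem}, it contains a {\it
plastikstufe} $\Pi$. This is a compact submanifold of dimension $n+1$, the
product of a 2-disc with a closed manifold, on which the contact structure
induces the product of that manifold with the singular foliation of a
2-dimensional overtwisted disc. We use Niederkr\"uger's theorem \cite{nie} (see
also \cite{ah}, \cite[\S4]{mnw}) in the following form.

\begin{lem}\label{bishop}
After a modification of $J_0$, and of $\partial X$ inside its symplectization,
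in a relatively compact neighborhood of $\Pi$ disjoint from the negative end,
one obtains a $d\lambda$-tame almost complex structure $J$ with the following
property. There is a family of $J$-holomorphic discs
$u:(\D,\partial\D)\rightarrow(X,\Pi)$, of uniformly bounded area
$\int u^*d\lambda$, whose images are not all contained in one compact subset of
$X$.
\end{lem}
\begin{proof}
The theorem in \cite{nie} is stated for compact fillings. Its proof uses
compactness only in order to apply Gromov's theorem, as we now recall. One takes
$J$ standard near the singular set of $\Pi$, and such that $\partial X$ is
$J$-convex. The discs which come close to the singular set then form an explicit
regular family, the Bishop family. One considers the component of the moduli
space which contains it.

By the maximum principle and the Hopf lemma, a disc in this component meets
$\partial X$ only along $\partial\D$, and its boundary crosses, transversally
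and exactly once, each leaf issuing from the singular set. This bounds the area
by a constant depending only on $\lambda|_\Pi$, prevents the disc from reaching
$\partial\Pi$, and excludes the bubbling of discs. It also shows that all the
points near $\partial\D$ are injective points, so regularity is achieved by a
perturbation of $J$ near $\Pi$. There are no holomorphic spheres, because $X$ is
exact.

If all these discs stayed in a compact set, Gromov's theorem would show that the
moduli space, with the small Bishop discs removed, is a compact manifold. The
boundaries of its discs would sweep out a null-homology mod 2, in the complement
of the singular set in $\Pi$, of the boundary of a tubular neighborhood of that
set. No such null-homology exists.
\end{proof}

It remains to show that the discs cannot escape. This is where we use that
$\alpha$ is hypertight.

\begin{lem}\label{conf}
For every $A>0$, the $J$-holomorphic discs with boundary on $\Pi$ and area at
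most $A$ are all contained in a compact subset of $X$.
\end{lem}
\begin{proof}
We first show that $a$ is bounded from below on these discs. Otherwise there are
discs $u_k$, and points $z_k$, with $a(u_k(z_k))\rightarrow-\infty$. Choose a
regular value $\ell_k\in(-2,-1)$ of $a\circ u_k$, and let $\Delta_k$ be the
component of $u_k^{-1}(\{a\le\ell_k\})$ which contains $z_k$. It is a compact
domain with smooth boundary in the interior of $\D$. On $\Delta_k$ we project
$u_k$ to $\R\times N$, and write the result as $(a_k,f_k)$. The Cauchy--Riemann
equation gives
\begin{equation}\label{cr}
f_k^*\alpha=*\,da_k,\qquad d*da_k=f_k^*d\alpha\ge0 .
\end{equation}
The outward normal derivative of $a_k$ along $\partial\Delta_k$ is positive. By
(\ref{cr}), $u_k^*\lambda$ is then positive on each component of
$\partial\Delta_k$, with its boundary orientation. If $\Delta_k$ had a hole,
Stokes' theorem would give a negative area to the restriction of $u_k$ to this
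hole. So $\Delta_k$ is a disc. We identify it conformally with $\D$, in such a
way that $z_k$ corresponds to $0$.

By Stokes' theorem again,
$$\int_{\Delta_k}f_k^*d\alpha=\int_{\partial\Delta_k}f_k^*\alpha
=e^{-\ell_k}\int_{\Delta_k}u_k^*d\lambda\le e^2A .$$
The same bound holds for the Hofer energy of $(a_k,f_k)$, which is the supremum
of the integrals of $d(\varphi(a)\alpha)$ over all non-decreasing functions
$\varphi:\R\rightarrow[0,1]$. Green's formula and (\ref{cr}) give
$$\ell_k-a_k(0)=\frac{1}{2\pi}\int_{\D}\log\frac{1}{|z|}\ f_k^*d\alpha .$$
The left hand side tends to infinity, while the contribution of $\{|z|\ge1/2\}$
to the right hand side is bounded. So the derivatives of $f_k$ are not uniformly
bounded on $\{|z|\le1/2\}$.

As $N$ is compact, the usual rescaling, together with translations in $a$,
produces a non-constant holomorphic plane of finite Hofer energy in
$\R\times N$. By \cite[Theorem 31]{ho}, the projections to $N$ of a sequence of
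large circles in this plane converge to a closed Reeb orbit of $\alpha$. This
orbit is contractible in $N$, which is a contradiction.

Thus the discs lie in $X_R:=X\smallsetminus\{a<-R\}$, for some $R$. Before the
modification near $\Pi$, the covering group acts on $X_R$ with compact quotient
and preserves $J_0$, and the modification has compact support. After adding an
outer collar to $X$, the monotonicity lemma therefore holds with uniform
constants $\delta,\varepsilon>0$: a non-constant holomorphic disc through a point
$x\in X_R$, whose boundary misses the ball $B(x,\delta)$, has area at least
$\varepsilon$ in this ball. Consequently our discs stay within distance
$2\delta(1+A/\varepsilon)$ of $\Pi$, hence in a compact set.
\end{proof}

Lemmas \ref{bishop} and \ref{conf} contradict each other. So $\tilde M$ is tight,
and Proposition \ref{tight} is proved.

\begin{proof}[Proof of Theorem \ref{main}]
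We may suppose $M$ connected. By (A), the given homotopy class contains a contact
structure $\xi$. Theorem \ref{cob} provides an admissible cobordism $(C,\Lambda)$
from $(M,\xi)$ to some $N$, and $\Lambda|_N$ is hypertight. Proposition \ref{rev}
gives a Weinstein cobordism from $N$ to $(M,\xi')$, where $\xi'$ lies in the
given class. By Proposition \ref{tight}, $\xi'$ is universally tight.
\end{proof}

\obs Contact homology, as constructed by Pardon \cite{pa}, gives a second proof
that $\xi'$ is tight, independent of Lemmas \ref{bishop} and \ref{conf}. The
Weinstein cobordism induces a unital homomorphism from the contact homology of
$(M,\xi')$ to that of $N$. The latter is non-zero, because $N$ is hypertight. So
the contact homology of $(M,\xi')$ is non-zero too, whereas it vanishes for
overtwisted structures \cite{bvk}, \cite{cmp}, \cite{pa}.

\section{Compact manifolds admitting tight contact structures}

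\begin{corr}\label{iff}
A compact oriented manifold of odd dimension at least 5 admits a positive,
universally tight contact structure if and only if its tangent bundle is stably
complex. In dimension 5, this means that its third integral Stiefel--Whitney
class vanishes.
\end{corr}
\begin{proof}
The condition is clearly necessary. Conversely, a stable complex structure can
be made compatible with the orientation by a reflection in a trivial summand.
The fiber of (\ref{stab}) is $2n$-connected, so this structure comes from an
almost contact structure, and Theorem \ref{main} applies. In dimension 5, the
fiber $SO(6)/U(3)$ is $\C\mathbb{P}^3$, so the third integral Stiefel--Whitney
class is the only obstruction \cite{ge3}.
\end{proof}

In particular, the answer does not depend on the orientation. This fails for the
Poincar\'e sphere in dimension 3 \cite{eh}.

\begin{corr}\label{ex}
Every homotopy sphere of odd dimension at least 5 admits a tight contact
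structure. Every compact real hyperbolic manifold of odd dimension at least 5 has
a finite covering which admits a universally tight contact structure.
\end{corr}
\begin{proof}
Homotopy spheres are stably parallelizable \cite{km}, and so are suitable finite
coverings of compact hyperbolic manifolds \cite{su}.
\end{proof}

Many of these manifolds are out of reach of the classical constructions. Some
homotopy 9-spheres have no Stein fillable contact structure \cite{bcs}. Neither
does a hyperbolic manifold $M$ of dimension at least 5: a Stein filling would have
the same fundamental group as $M$, hence would retract onto its own boundary,
since $M$ is aspherical. Nor does $M$ carry a normal $CR$ structure. The closure of
the corresponding Reeb flow would be a torus, and a compact aspherical manifold
whose fundamental group has trivial center admits no non-trivial circle action
\cite{cr}.
\smallskip

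Theorem \ref{cob} also has consequences which hold in every dimension.

\begin{corr}\label{dom}
For every compact connected contact manifold $M$ there are a hypertight contact
manifold $N$ and a map $N\rightarrow M$ of degree one, compatible with the complex
structures on $\R\oplus TN$ and $\R\oplus TM$.

Every Liouville domain is a subdomain, and a retract, of a Liouville domain in
which no closed Reeb orbit of the boundary is null-homologous.
\end{corr}
\begin{proof}
For the first claim we restrict to $N$ the retraction of an admissible cobordism.
It has degree one because $N$ is homologous to $M$. For the second we attach an
admissible cobordism to the boundary of the domain, and extend $\Theta$ by $1$ and
$r$ by the identity.
\end{proof}

\obs Our method produces a cobordism with non-empty concave end. It does not
decide whether every almost contact structure in dimension at least 5 is homotopic
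to a strongly, or even weakly, fillable contact structure.

\end{document}
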